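\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\f}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathbf M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{proof}{\par\medskip\noindent{\bf Proof }}{\hfill$\Box$\par\medskip}
\newenvironment{defn}{\par\medskip\noindent{\bf Definition }}{\par\medskip}
\newenvironment{ex}{\par\medskip\noindent{\bf Example }}{\par\medskip}
\newenvironment{notn}{\par\medskip\noindent{\bf Notation }}{\par\medskip}
\newenvironment{Remarks}{\par\medskip\noindent{\bf Remarks }}{\par\medskip}
\newenvironment{question}{\par\medskip\noindent{\bf Question }}{\par\medskip}

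\begin{document}
\title{Selmer Groups of Infinite $\Lambda(H)$--Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $E$ be an elliptic curve without complex multiplication over a number field $F$, with good ordinary reduction above a prime $p\geqslant5$. Enlarge $F$ so that it contains the $p$-division points, and put
\[
F_\infty=F(E_{p^\infty}),\qquad G=\Gal(F_\infty/F),\qquad H=\Gal(F_\infty/F^{cyc}),\qquad\Gamma=G/H,
\]
where $F^{cyc}$ is the cyclotomic $\z_p$--extension. Write $\CC_p(E/L)$ for the Pontrjagin dual of the $p^\infty$--Selmer group over $L$. The modules $\CC_p(E/F^{cyc})$ and $\CC_p(E/F_\infty)$ are expected, following Mazur and Harris, to be torsion over the Iwasawa algebras $\Lambda(\Gamma)$ and $\Lambda(G)$. The first then has a finite $\z_p$--rank, its $\lambda$-invariant, whatever its $\mu$-invariant may be. The corresponding invariant of the second is its $\Lambda(H)$--rank
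\begin{equation}\label{rank}
\dim_{K(H)}\big(K(H)\otimes_{\Lambda(H)}\CC_p(E/F_\infty)\big),
\end{equation}
where $K(H)$ is the skew field of fractions of $\Lambda(H)$.

Coates and Howson \cite{CH} asked whether (\ref{rank}) is always finite. It is so if some curve isogenous to $E$ has cyclotomic $\mu$-invariant zero. Assuming the two torsion conjectures, Howson \cite[Theorem 2.8]{Ho} proved the finiteness of a substitute, the alternating sum of the $\z_p$--ranks of the $H$--homology groups. She left the original question open at the end of \cite[\S2.2]{Ho}.

We show that the answer is no. For $p=5$ and any finite Galois extension $F$ of $\q$ containing $\q(\mu_5,\sqrt6)$, we construct infinitely many curves for which both torsion conjectures hold and (\ref{rank}) is the cardinality of the continuum (Theorem \ref{main}). The result is unconditional.

The question was later subsumed in the $\mathfrak M_H(G)$--conjecture, which says that $\CC_p(E/F_\infty)$ modulo its $p$-power torsion is finitely generated over $\Lambda(H)$. This was made over $\q$ in \cite{CFKSV}, where it underlies the ${\rm GL}_2$ main conjecture; see \cite{CS} and \cite{Lim} for number fields, and \cite{KMS} for failures of an analogous property of signed Selmer groups. Our curves violate the conjecture over number fields. But infinite rank is a strictly stronger conclusion. It cannot be reached by the usual test for the conjecture, the comparison of $\mu$-invariants in \cite[Lemma 5.3]{CFKSV}, as the example in \S1 shows.

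In the first section we therefore attach to a $\Lambda(G)$--module a homogeneous form with coefficients in $\f_p((T))$, and prove that finite rank forces this form to be defined over $\f_p$. The second section constructs the curves. The third locates the zeros of their forms, by a reciprocity law in which a prime of bad reduction contributes a pole whose order is the number of primes of $F^{cyc}$ above it.

Several ingredients have precedents. Positive $\mu$-invariants are obtained from odd characters in \cite[\S5]{Gr}, and Drinen \cite{Dr} found that over a number field they can persist throughout an isogeny class. Trifkovi\'c \cite{Tr} used primes of bad reduction to prove the vanishing of $\mu$-invariants. Combining reciprocity with Chebotarev's theorem is Kolyvagin's idea. We control the bad primes by Kai's number field version \cite{Kai} of the theorem of Green, Tao and Ziegler, as Koymans and Pagano \cite{KP} did for $2$-descent.

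\section{Ranks over $\Lambda(H)$}

In this section $p$ is any odd prime and $G=H\times\Gamma$, where $H$ is a uniform pro-$p$ group of dimension $d$ and $\Gamma\cong\z_p$. We write $\Lambda(\Gamma)=\z_p[[T]]$, $\Omega(G)=\Lambda(G)/p$ and $k=\f_p((T))$. Let $I$ be the augmentation ideal of $\Omega(H)$ and set
\[
A=\varprojlim_n\ k\otimes_{\f_p}\Omega(H)/I^n .
\]
This is a local ring containing $\Omega(G)$, with residue field $k$. Let $\mm$ be its maximal ideal. By \cite[Theorem 7.24]{DDMS} its graded ring is a polynomial ring $k[X_1,\dots,X_d]$, in which that of $\Omega(H)$ is $\f_p[X_1,\dots,X_d]$. We regard these polynomials as functions on $\Hom(H,\f_p)\otimes\bar k$.

\begin{defn}
Let $M$ be a finitely generated $\Lambda(G)$--module. Suppose that $A\otimes_{\Lambda(G)}M\cong A^n/A^nf$ for an $n\times n$ matrix $f$ with entries in $\mm$. Let $f_1$ be the matrix of linear forms obtained by reducing $f$ modulo $\mm^2$. If $\Phi=\det f_1$ is non-zero, we call it a {\em tangent form} of $M$.
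\end{defn}

\begin{prop}\label{crit}
Suppose that $M$ has no $p$--torsion, and has a tangent form $\Phi$ which is not a scalar multiple of a form with coefficients in $\f_p$. Then $M$ has $\Lambda(H)$--rank $2^{\aleph_0}$.
\end{prop}

\begin{proof}
Choose $m_1,\dots,m_n\in M$ whose images are a basis of $(A\otimes M)/\mm$. A change of basis of $A^n$ only scales $\Phi$, so we may suppose that $1\otimes m_i$ is the image of the standard basis vector $\mathbf e_i$. Let $\Phi_0$ be a scalar multiple of $\Phi$ with one coefficient equal to $1$, and let $k_0\subset k$ be the countable field generated by its coefficients. There is a family of $2^{\aleph_0}$ series $g_j\in\z_p[[T]]$ whose reductions $\bar g_j$ are algebraically independent over $k_0$. Let $k_1$ be the field generated over $\f_p$ by the $\bar g_j$.

The rank is at most $\#M\leqslant2^{\aleph_0}$. Suppose it is smaller. Then for each $i$ the elements $g_jm_i$ are dependent over $\Lambda(H)$, so $m_i$ is killed by a finite sum
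\[
s_i=\sum_j\lambda_{ij}g_j,\qquad\lambda_{ij}\in\Lambda(H).
\]
As $M$ has no $p$--torsion, we may take the $\lambda_{ij}$, for each $i$, not all divisible by $p$. The $\bar g_j$ are linearly independent over $\f_p$. Hence the image $\bar s_i$ of $s_i$ in $A$ is non-zero, and its initial form $\sigma_i$ has coefficients in $k_1$.

Now $\bar s_i\mathbf e_i=b_if$ for some row $b_i\in A^n$. Let $\beta_i$ be the homogeneous part of $b_i$ of lowest degree. Since $\Phi\ne0$ we have $\beta_if_1\ne0$, and so $\beta_if_1=\sigma_i\mathbf e_i$. Taking determinants, $\Phi_0$ divides the non-zero polynomial $\sigma_1\cdots\sigma_n\in k_1[X_1,\dots,X_d]$. Its coefficients are therefore algebraic over $k_1$. By the choice of the $g_j$, an element of $k_0$ which is algebraic over $k_1$ is algebraic over $\f_p$. But $\f_p$ is algebraically closed in $k$. Thus $\Phi_0$ has coefficients in $\f_p$, contrary to hypothesis.
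\end{proof}

\begin{ex}
Take $H=\z_p^2$, so that $\Lambda(G)=\z_p[[X_1,X_2,T]]$, and consider
\[
M=\Lambda(G)/(p+X_1),\qquad M'=\Lambda(G)/(p+X_1+TX_2).
\]
Neither has $p$--torsion. Both have $H$--coinvariants $\Lambda(\Gamma)/p$ and no higher $H$--homology, so neither is finitely generated over $\Lambda(H)$. Yet $M$ has $\Lambda(H)$--rank zero, whereas $M'$ has tangent form $X_1+TX_2$ and rank $2^{\aleph_0}$.
\end{ex}

\section{A Family of Elliptic Curves}

From now on $p=5$. The rest of the paper proves the following.

\begin{thm}\label{main}
Let $F$ be a finite Galois extension of $\q$ containing $\mu_5$ and a real quadratic field $K$ in which $5$ splits. There are infinitely many elliptic curves $E/F$, pairwise non-isogenous over $\overline\q$, without complex multiplication, with $E_5\subset E(F)$ and with good ordinary reduction above $5$, such that
\begin{enumerate}
\item[(i)] $\CC_5(E/F^{cyc})$ is $\Lambda(\Gamma)$--torsion, with positive $\mu$-invariant;
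\item[(ii)] $\CC_5(E/F_\infty)$ is $\Lambda(G)$--torsion, with $\mu$-invariant zero;
\item[(iii)] $\CC_5(E/F_\infty)$ has $\Lambda(H)$--rank $2^{\aleph_0}$.
\end{enumerate}
\end{thm}

\begin{notn}
Let $\mathfrak p_1,\mathfrak p_2$ be the primes of $K$ above $5$, let $\Sigma_i$ be the set of primes of $F$ above $\mathfrak p_i$, and let $S_0=\Sigma_1\cup\Sigma_2$. For a finite set $S\supset S_0$, let $F^S$ be the maximal extension of $F$ unramified outside $S$, and $G_S=\Gal(F^S/F)$. Put $\OO=\Omega(\Gamma)=\f_5[[T]]$ and $k=\f_5((T))$. The valuation $\ord$ on $\bar k$ has $\ord T=1$. Let $\iota$ be the involution of $\OO$ inverting $\Gamma$, and $\kappa:G_S\to\Gamma\subset\OO^\times$ the tautological character. Cochains are continuous.

If $v\nmid5$ has Frobenius element $\phi_v$, we call
\[
d(v)=\ord(\kappa(\phi_v)-1)
\]
the {\em depth} of $v$. It is the number of primes of $F^{cyc}$ above $v$. If ${\rm N}v\not\equiv1\bmod5^s$ then $d(v)<5^s$.
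\end{notn}

\subsection{Classes with half of the local conditions}

No finite prime splits completely in $F^{cyc}$. Hence $H^0(F_v,k(\kappa))$ vanishes for every finite $v$, and by local duality so does $H^2(F_v,k(\kappa))$. The local Euler characteristic formula gives
\begin{equation}\label{loc}
H^1(F_v,k(\kappa))=0\qquad(v\nmid5).
\end{equation}
Thus every cocycle $G_S\to k(\kappa)$ vanishes on the inertia groups away from $5$, and factors through $G_{S_0}$. For $i=1,2$ define
\[
W_i=\ker\Big(H^1(G_{S_0},k(\kappa))\longrightarrow\bigoplus_{v\in\Sigma_{3-i}}H^1(F_v,k(\kappa))\Big).
\]
An automorphism of $F$ which is non-trivial on $K$ interchanges these two spaces. Let $r$ be their common dimension over $k$.

\begin{lem}\label{positive}
We have $r\geqslant1$.
\end{lem}

\begin{proof}
Define $k_K$ and $\kappa_K$ for $K^{cyc}/K$ as $k$ and $\kappa$ were defined for $F^{cyc}/F$. Then $k_K$ is a finite extension of $k$ and $\kappa_K$ extends $\kappa$. Let $\omega$ be the character of $\mu_5$, and put $N=k_K(\kappa_K\omega)$. Both complex conjugations of $K$ act on $N$ by $-1$. By Tate's global Euler characteristic formula, the classes in $H^1(K,N)$ unramified outside $5$ form a space of dimension at least $2$. On the other hand $H^1(K_{\mathfrak p_2},N)$ has dimension $1$, since $K_{\mathfrak p_2}=\q_5$ and the local $H^0$ and $H^2$ vanish. So some non-zero class is trivial at $\mathfrak p_2$. As $H^0(F,N)=0$, it restricts to a non-zero element of $W_1\otimes_kk_K$.
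\end{proof}

Fix cocycles $x_{i1},\dots,x_{ir}$ representing a basis of $W_i$. Multiplying by a power of $T$, we arrange that they take values in $\OO$, and that at each $v\in\Sigma_{3-i}$ they are coboundaries of elements of $\OO$.

\begin{lem}\label{cheb}
There is an integer $c\geqslant0$ with the following property. For each power $m>c+1$ of $5$, there is a set $Q$ of $r$ primes of depth $m$, avoiding any given finite set, with Frobenius elements $\phi_v\in G_{S_0}$ such that
\[
\ord\det\big(x_{il}(\phi_v)\big)_{1\leqslant l\leqslant r,\ v\in Q}\leqslant c\qquad(i=1,2).
\]
\end{lem}

\begin{proof}
The $x_{il}$ restrict to homomorphisms on $U=\Gal(F^{S_0}/F^{cyc})$. For fixed $i$ these are linearly independent over $k$, because $H^1(\Gamma,k(\kappa))=0$. The image $Z$ of $U$ in $k^r\times k^r$ under all the $x_{il}$ is closed and stable under $\kappa(G_{S_0})$. It is therefore an $\OO$--module, and is Zariski dense in its $k$--span $kZ$. Since $kZ$ maps onto each factor $k^r$, each of the two determinants is a non-zero polynomial on $(kZ)^r$. Their product does not vanish on $Z^r$. So there are $u_1,\dots,u_r\in U$ with $\det(x_{il}(u_j))\ne0$ for both $i$. Let $c$ bound the two valuations.

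Let $\gamma\in G_{S_0}$ have $\kappa(\gamma)=1+T$. Then
\[
\kappa(u_j\gamma^m)=1+T^m,\qquad x_{il}(u_j\gamma^m)=x_{il}(u_j)+T^{m-1}x_{il}(\gamma).
\]
Hence the elements $u_j\gamma^m$ satisfy the conditions asked of the $\phi_v$. These conditions are open, and Chebotarev's theorem finishes the proof.
\end{proof}

\subsection{Prescribing the bad reduction}

We use the following consequence of \cite[Theorem 1.1]{Kai}. Here $O_F$ is the ring of integers of $F$.

\begin{thm}[Kai]\label{kai}
Let $\psi_1,\dots,\psi_t\in O_F[Y_1,Y_2]$ have degree one and pairwise linearly independent linear parts. Suppose that for every prime $v$ there is a point of $O_F^2$ at which all the $\psi_j$ are prime to $v$. Then there is a point of $O_F^2$ at which each $\psi_j$ generates a power of a non-zero prime ideal.
\end{thm}

For a line $L\subset E_5$, we say that $E$ has {\em type} $L$ at $v\nmid5$ if it is a Tate curve over $F_v$, its Tate parameter has valuation exactly $5$, and $L$ is the image of $\mu_5$. A generator of tame inertia then acts on the Tate module as $1+5N$, where $N$ modulo $5$ has both kernel and image equal to $L$.

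\begin{prop}\label{curves}
There are a finite set $S_2\supset S_0$ and a constant $d_0$, depending only on $F$, with the following property. For any disjoint finite sets $Q_1,Q_2$ of primes outside $S_2$, there is an elliptic curve $E/F$ with an $F$--rational basis $e_1,e_2$ of $E_5$ such that
\begin{enumerate}
\item[(a)] at $v\in\Sigma_i$ the reduction is good and ordinary, and $e_i$ reduces to zero;
\item[(b)] $E$ has type $\langle e_i\rangle$ at each $v\in Q_i$, and type $\langle e_1+e_2\rangle$ at some other prime;
\item[(c)] every prime of bad reduction outside $Q_1\cup Q_2$ has depth at most $d_0$.
\end{enumerate}
\end{prop}

\begin{proof}
We recall the structure of $X(5)$; see \cite[Chapter 10]{KM}. Triples $(E,e_1,e_2)$ with a fixed value of the Weil pairing are classified by the complement in $\mathbb P^1_F$ of twelve rational cusps. Let these be the zeros of linear forms $\ell_1,\dots,\ell_{12}$ over $O_F$. Near a cusp the universal curve is the Tate curve and $q^{1/5}$ is a local parameter. The cusp determines which line of $\f_5^2$ corresponds to $\mu_5$, and every line occurs.

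Consequently there is a finite set $S_1\supset S_0$ such that the following hold for $v\notin S_1$ and $P\in O_{F_v}^2$. We have ${\rm N}v\geqslant12$, and the $\ell_j$ are pairwise independent modulo $v$. If all the $\ell_j(P)$ are units, the curve attached to $P$ has good reduction. If $\ell_j(P)$ is a uniformiser and the others are units, its type is the line of the $j$-th cusp. In this last case we say that $P$ {\em meets} the $j$-th cusp.

Choose distinct primes outside $S_1$: one prime $v_*$, and for each $j$ one prime $v_{j,\mathfrak a}$ in each ideal class $\mathfrak a$. Adjoin them to $S_1$ to form $S_2$. Fix $v_0\mid5$, and choose $s$ so that the norms to $\q_5$ of the units of $F_{v_0}$ take more than twelve values modulo $5^s$. Let $d_0$ be at least $5^s$ and at least the depth of every prime of $S_2\setminus S_0$.

Put $S_3=S_2\cup Q_1\cup Q_2$. We choose points $P_v\in O_{F_v}^2$ for $v\in S_3$, with no $\ell_j(P_v)$ zero. For $v\mid5$ we require (a). This is an open condition. It can be met by a suitable basis on $X_0(11)$, which has good ordinary reduction at $5$ and $5$--torsion $\mu_5\oplus\z/5$. At the other primes of $S_1$ the choice is arbitrary. At $v_*$ and on $Q_1\cup Q_2$, let $P_v$ meet a cusp of the type required by (b). Finally, for each $j$, let $P_v$ meet the $j$-th cusp at one of the primes $v_{j,\mathfrak a}$, and let all twelve forms be units at the rest. We select that one prime so that
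\[
\prod_{v\in S_3}v^{\ord_v\ell_j(P_v)}
\]
is a principal ideal, with generator $c_j$, say. The numbers
\[
n_j=\prod_{v\mid5}{\rm N}_{F_v/\q_5}\big(\ell_j(P_v)/c_j\big)
\]
are $5$-adic units. Multiplying $P_{v_0}$ by a unit multiplies them all by its norm. By the choice of $s$ we may thus arrange that $n_j\not\equiv1\bmod5^s$ for every $j$.

Let $b\in O_F$ generate a sufficiently high power of $\prod_{v\in S_3}v$, and take $P_0\in O_F^2$ congruent to every $P_v$ modulo $b$. Define
\[
\psi_j(Y)=\ell_j(P_0+bY)/c_j\in O_F[Y_1,Y_2].
\]
The values of $\psi_j$ are units at $S_3$ and have norm congruent to $n_j$ modulo $5^s$. For $v\notin S_3$ the local hypothesis of Theorem \ref{kai} holds because the projective line modulo $v$ has more than twelve points. So there is $Y$ for which each $\psi_j(Y)$ generates a power of a prime $\mathfrak q_j$. Norms from $F$ are positive, hence ${\rm N}\mathfrak q_j\not\equiv1\bmod5^s$ and $d(\mathfrak q_j)\leqslant d_0$. The curve attached to $P_0+bY$ satisfies (a) and (b), and has good reduction outside $S_3$ and the $\mathfrak q_j$. This gives (c).
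\end{proof}

We now fix powers $m_1,m_2$ of $5$ with
\begin{equation}\label{m}
m_1>d_0+2c+1,\qquad m_2>m_1+2c.
\end{equation}
Lemma \ref{cheb} supplies disjoint sets $Q_1,Q_2$ outside $S_2$, of depths $m_1,m_2$. Let $E$ be a curve given by Proposition \ref{curves}. Its $j$-invariant is not integral, so it has no complex multiplication. As $Q_1$ may avoid any finite set, we obtain infinitely many geometric isogeny classes in this way. It remains to prove (i)--(iii) for $E$.

Lift $e_1,e_2$ to a basis of the Tate module $\TT$. Then $G\subset1+5M_2(\z_5)$ and $H=G\cap{\rm SL}_2(\z_5)$. By (b), $H$ contains three elements $1+5N$ for which the matrices $N$ span $\mathfrak{sl}_2(\f_5)$ modulo $5$. This space is the Frattini quotient of the first congruence subgroup of ${\rm SL}_2(\z_5)$. So $H$ is that whole subgroup, and is uniform. It follows that $G$ contains the scalar $\sqrt{\det g}\in1+5\z_5$ for each $g\in G$. Hence $G=H\times\Gamma$, with $\Gamma$ identified with the scalars, and \S1 applies.

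Define $a_1,a_2\in\Hom(H,\f_5)$ by $a_1(1+5N)=N_{12}$ and $a_2(1+5N)=N_{21}$ modulo $5$. Then
\begin{equation}\label{ram}
a_j\text{ is non-zero on inertia at }v\in Q_j\text{, and zero on inertia at }v\in Q_{3-j}.
\end{equation}

\section{The Tangent Form of the Selmer Group}

\subsection{A presentation}

Let $S$ consist of $S_0$ and the primes of bad reduction. For $v\mid5$ let $\TT_v^-$ be the Tate module of the reduced curve, a quotient of $\TT$ of rank one. For a compact or discrete $\Lambda(G)$--module $N$, form the Selmer complex
\[
C(N)={\rm Cone}\Big(C^\bullet(G_S,\TT\otimes N)\longrightarrow\bigoplus_{v\mid5}C^\bullet(F_v,\TT_v^-\otimes N)\Big)[-1].
\]
For compact $N$ we put $C(N[1/T])=C(N)[1/T]$. By (\ref{loc}), Proposition \ref{curves}(a) and the vanishing of the local $H^0$,
\begin{equation}\label{W}
H^1(C(k))=W_1e_1\oplus W_2e_2.
\end{equation}

\begin{lem}\label{complex}
There is a complex $P=[P_2\to P_1\to P_0]$ of finitely generated free $\Lambda(G)$--modules, of Euler characteristic zero, such that $\Hom_{\Lambda(G)}(P,N)$ computes the cohomology of $C(N)$, functorially in $N$. Moreover:
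\begin{enumerate}
\item[(1)] $H_0(P)$ is finitely generated over $\z_5$;
\item[(2)] $X=H_1(P)$ is isomorphic to $\CC_5(E/F_\infty)$ modulo modules which are finitely generated over $\Lambda(H)$;
\item[(3)] $H_1(\Lambda(\Gamma)\otimes P)$ is isomorphic to $\CC_5(E/F^{cyc})$ modulo modules which are finitely generated over $\z_5$.
\end{enumerate}
\end{lem}

\begin{proof}
The construction is standard; compare \cite[Proposition 1.6.5]{FK}. As a functor of $N$, the complex $C(N)$ is represented by a complex of compact projective $\Lambda(G)$--modules. Since $\Lambda(G)$ is local, this is homotopy equivalent to a minimal complex $P$, in which $P_i$ is free of rank $\dim H^i(C(\f_5))$.

The groups $G_S$ and $\Gal(\overline F_v/F_v)$ have cohomological dimension at most $2$ at $5$. Also $H^2(G_S,\mu_5)$ maps onto $\bigoplus_{v\mid5}H^2(F_v,\mu_5)$, because $S$ contains a finite prime not above $5$. As $E_5\cong\mu_5^2$, we get $P_i=0$ for $i\geqslant3$. By Tate's formulae, the global and the local parts of $C(\f_5)$ both have Euler characteristic $-[F:\q]$. So that of $P$ is zero.

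Take for $N$ the Pontrjagin dual of $\Lambda(G)$. Then $H^i(C(N))$ is dual to $H_i(P)$. By Shapiro's lemma $H^0(C(N))\subset E_{5^\infty}$, which gives (1). By \cite{CG}, the local condition at $v\mid5$ defined by $\TT_v^-$ is the Kummer condition over $F_\infty$. Hence there is an exact sequence
\[
\bigoplus_{v\mid5}H^0(F_v,\TT_v^-\otimes N)\longrightarrow H^1(C(N))\longrightarrow\mathcal S'\longrightarrow0,
\]
where $\mathcal S'$ is the Selmer group with its conditions at $S\setminus S_0$ omitted. The quotient of $\mathcal S'$ by the Selmer group embeds in $\bigoplus_{v\in S\setminus S_0}H^1(F_v,\TT\otimes N)$. The dual of each local term here is induced from a finitely generated $\z_5$--module on a decomposition group in $G$. That group has open image in $\Gamma$, so the induced module is finitely generated over $\Lambda(H)$. This proves (2). The same argument with the dual of $\Lambda(\Gamma)$ proves (3).
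\end{proof}

Let $D$ be the localisation of $\Lambda(\Gamma)$ at $(5)$. Both $A$ and $D$ are local rings with residue field $k$, and $k\otimes H_0(P)=0$. Put $n=2r$, which is positive by Lemma \ref{positive}. By (\ref{W}) and the vanishing of the Euler characteristic, removing contractible summands leaves
\begin{equation}\label{minimal}
A\otimes P\simeq[A^n\overset f\longrightarrow A^n],\qquad D\otimes P\simeq[D^n\overset{5f_0}\longrightarrow D^n]
\end{equation}
in degrees $2$ and $1$, where $f$ has entries in $\mm$ and $f_0$ has entries in $D$. We put $\Phi=\det f_1$, as in \S1. We do not yet know that $\Phi\ne0$.

\subsection{A reciprocity law}

We study $\Phi$ and $\det f_0$ together, by means of two kinds of coefficient ring $R$.
\begin{enumerate}
\item[(I)] Let $k'/k$ be a finite extension, with integers $\OO'$, and let $a\in\Hom(H,\f_5)\otimes\OO'$. Take $R=\OO'[\varepsilon]$ with $\varepsilon^2=0$. Here $h\in H$ acts by $1+\varepsilon a(h)$, and $\Gamma$ acts by $\kappa$.
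\item[(II)] Take $R=\Lambda(\Gamma)/25$, with $\varepsilon=5$, $k'=k$ and $\OO'=\OO$.
\end{enumerate}
Call $R$ {\em degenerate} if the reduction map $H^1(C(R[1/T]))\to H^1(C(k'))$ is non-zero. By (\ref{minimal}), the image of this map is the kernel of $f_1(a)$ in case (I), and the kernel of $f_0$ modulo $5$ in case (II). So $R$ is degenerate exactly when $\Phi(a)=0$, respectively when $\det f_0\equiv0\bmod5$.

Put $\MM=\TT\otimes R$ and $M=\MM/\varepsilon=E_5\otimes\OO'(\kappa)$. In both cases $\varepsilon$ identifies $M$ with $\varepsilon\MM$. Fix an identification of $\mu_5$ with $\f_5$, and extend the Weil pairing $\langle\ ,\ \rangle$ bilinearly.

For $v\in S\setminus S_0$ fix a decomposition group, with Frobenius element $\phi_v$; on $Q_1\cup Q_2$ we use those of Lemma \ref{cheb}. Let $\tau_v$ be an element of inertia generating its maximal pro-$5$ quotient. The Hochschild--Serre spectral sequence shows that, after replacing $\tau_v$ by a power prime to $5$, the local Tate pairing of a cocycle $w$ with an unramified cocycle $y$, in dual unramified modules killed by $5$, is
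\begin{equation}\label{tame}
{\rm inv}_v(w\cup y)=\langle w(\tau_v),y(\phi_v)\rangle.
\end{equation}
Write the action of $\tau_v$ on $\MM$ as $1+\varepsilon N_v$, with $N_v\in{\rm End}_{\OO'}(M)$.

\begin{prop}\label{recip}
Suppose that $R$ is degenerate. Then there are cocycles $\xi_i=\sum_l\alpha_{il}x_{il}$, $i=1,2$, with all $\alpha_{il}\in\OO'$ and at least one of them a unit, such that $x=\xi_1e_1+\xi_2e_2$ satisfies
\begin{equation}\label{poles}
\sum_{v\in S\setminus S_0}\frac{\langle N_vx(\phi_v),\,y(\phi_v)\rangle}{\kappa(\phi_v)-1}\ \in\ \OO'
\end{equation}
for each of the $2r$ cocycles $y=\iota(x_{jl})e_j$ with values in $E_5\otimes\OO(\kappa^{-1})$.
\end{prop}

\begin{proof}
By hypothesis there is a cocycle $z:G_S\to\MM[1/T]$ which has non-zero class modulo $\varepsilon$, and whose image $z^-$ in $\TT_v^-\otimes R[1/T]$ is a coboundary at each $v\mid5$. We may change $z$ by a coboundary and multiply it by a unit of $R[1/T]$. By (\ref{W}), we can thus make its reduction a cocycle $x$ of the stated shape.

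Compose $x$ with a continuous section $M\to\MM$ taking $0$ to $0$, and call the resulting cochain $\tilde x$. Then $z=\tilde x+\varepsilon u$ for a cochain $u:G_S\to M[1/T]$. We have $\varepsilon\,du=-d\tilde x$, and $d\tilde x$ takes values in $\varepsilon\MM$. So $du$ takes values in $M$, and $u$ defines a cocycle
\[
\bar u:G_S\longrightarrow M[1/T]/M.
\]
Global reciprocity gives $\sum_{v\in S}{\rm inv}_v(\bar u\cup y)=0$ in $k'/\OO'$. (Only finite modules are involved, since $\bar u$ is killed by a power of $T$.) We compute the terms.

Let $v\mid5$, and write $z^-=db$. By our normalisation of the $x_{il}$, the cocycle $x^-$ is the coboundary of an element of $M^-$. As $M^-[1/T]$ has no local invariants, $b$ reduces to that element. Thus $b=\tilde b+\varepsilon b_1$ with $\tilde b\in\MM^-$ and $b_1\in M^-[1/T]$. Then $\varepsilon(u^--db_1)=d\tilde b-\tilde x^-$ takes values in $\varepsilon\MM^-$, so $\bar u^-$ is a coboundary. Hence the class of $\bar u$ at $v$ comes from the line of $E_5$ which reduces to zero. The same holds for $y$: it takes values in that line if $v\in\Sigma_j$, and is a coboundary otherwise. A line is isotropic, so the term at $v$ is zero.

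Let $v\nmid5$. By (\ref{loc}) we have $H^1(F_v,\MM[1/T])=0$, so locally $z=db$ with $b\in\MM[1/T]$. The reduction of $b$ must be $x(\phi_v)/(\kappa(\phi_v)-1)$. Since $\tilde x(\tau_v)=0$, the equation $z(\tau_v)=(\tau_v-1)b$ reads
\[
u(\tau_v)=\frac{N_vx(\phi_v)}{\kappa(\phi_v)-1}.
\]
Now (\ref{poles}) follows from (\ref{tame}).
\end{proof}

By Proposition \ref{curves}(c), each term of (\ref{poles}) outside $Q_1\cup Q_2$ has valuation at least $-d_0$. Hence
\begin{equation}\label{bound}
\ord\sum_{v\in Q_1\cup Q_2}\frac{\langle N_vx(\phi_v),y(\phi_v)\rangle}{\kappa(\phi_v)-1}\geqslant-d_0.
\end{equation}
Within a single set $Q_j$, however, there can be little cancellation.

\begin{lem}\label{size}
Let $i,i',j\in\{1,2\}$. Let $\xi=\sum_l\alpha_lx_{il}$, where the $\alpha_l$ lie in $\OO'$ and one of them is a unit, and let $\eta_v\in\f_5^\times$ for $v\in Q_j$. Then
\[
B_j(l)=\sum_{v\in Q_j}\eta_v\,\frac{\xi(\phi_v)\,\iota(x_{i'l}(\phi_v))}{\kappa(\phi_v)-1}
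\]
has valuation at least $-m_j$ for every $l$, and at most $2c-m_j$ for some $l$.
\end{lem}

\begin{proof}
The row $(T^{m_j}B_j(l))_l$ is obtained from the row $(\alpha_l)$ by multiplying by three integral matrices: $(x_{il}(\phi_v))$, a diagonal matrix of units, and the transpose of $(\iota(x_{i'l}(\phi_v)))$. The determinant of their product has valuation at most $2c$, by Lemma \ref{cheb}. Now apply Cramer's rule.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We begin with (i). Suppose that the ring in case (II) is degenerate. Take $x$ as in Proposition \ref{recip}, choose $i$ so that $\xi_i$ has a unit coefficient, and take $y=\iota(x_{il})e_i$. For $v\in Q_i$ the image of $N_v$ is spanned by $e_i$, so $v$ contributes nothing to (\ref{bound}). For $v\in Q_{3-i}$ the vector $N_vx(\phi_v)$ is an $\f_5^\times$--multiple of $\xi_i(\phi_v)e_{3-i}$. By Lemma \ref{size}, for some $l$ the sum in (\ref{bound}) has valuation at most $2c-m_1$. This contradicts (\ref{m}).

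So $f_0$ is invertible, and $H_1(D\otimes P)\cong k^n$. By Lemma \ref{complex}(3), $\CC_5(E/F^{cyc})$ is torsion with $\mu$-invariant $n>0$. This is (i). For the other assertions we locate the zeros of $\Phi$ on a line.

\begin{lem}\label{zeros}
If $t_1,t_2\in\bar k$ are not both zero and $\Phi(t_1a_1+t_2a_2)=0$, then $t_1t_2\ne0$ and
\[
\big|\ord(t_2/t_1)-(m_2-m_1)\big|\leqslant2c.
\]
\end{lem}

\begin{proof}
We may suppose that $t_1,t_2$ lie in $\OO'$ and that one of them is a unit. The ring in case (I) with $a=t_1a_1+t_2a_2$ is degenerate, and $N_v$ is the scalar $a(\tau_v)$. By (\ref{ram}), this is an $\f_5^\times$--multiple of $t_j$ when $v\in Q_j$. Choose $i$ so that $\xi_i$ has a unit coefficient, and this time take $y=\iota(x_{3-i,l})e_{3-i}$. Then (\ref{bound}) becomes
\[
\ord\big(t_1B_1(l)+t_2B_2(l)\big)\geqslant-d_0\qquad\text{for all }l,
\]
with $B_1,B_2$ as in Lemma \ref{size}.

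Put $w_j=\ord t_j-m_j$, allowing the value $+\infty$. The smaller of $w_1,w_2$ is at most $-m_1$. Suppose that $w_j+2c<w_{3-j}$ for some $j$, and choose $l$ with $\ord B_j(l)\leqslant2c-m_j$. The term $t_jB_j(l)$ then has strictly smaller valuation than the other. So the sum has valuation at most $w_j+2c\leqslant2c-m_1<-d_0$, which is impossible. Hence $w_1$ and $w_2$ are finite and differ by at most $2c$.
\end{proof}

In particular $\Phi(a_1)\ne0$, so $\Phi\ne0$. On considering initial forms we see that $f$ is injective. Therefore $A\otimes P_2\to A\otimes P_1$ is injective, and since $\Omega(G)\subset A$, so is $P_2/5\to P_1/5$. It follows that $P_2\to P_1$ is injective and that its cokernel has no $5$--torsion. The submodule $X$ of this cokernel has no $5$--torsion either. As $P$ has Euler characteristic zero and $H_0(P)$ is $\Lambda(G)$--torsion, $X$ is $\Lambda(G)$--torsion.

Modules finitely generated over $\Lambda(H)$ are $\Lambda(G)$--torsion with $\mu$-invariant zero, and $\mu$ is additive on torsion modules \cite[Lemma 2.7 and Proposition 1.8]{Ho}. So Lemma \ref{complex}(2) gives (ii).

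We next check that $\Phi$ is a tangent form of $X$. There is an exact sequence
\[
0\longrightarrow X/5\longrightarrow H_1(P/5)\longrightarrow H_0(P)[5]\longrightarrow0.
\]
Both $H_0(P)[5]$ and $H_0(P)/5$ are finite, so they vanish when $T$ is inverted. Thus the complex $(P/5)[1/T]$ has first homology $(X/5)[1/T]$, and its last differential is a split surjection. Its first homology therefore commutes with base change to $A$, and (\ref{minimal}) gives $A\otimes X\cong A^n/A^nf$.

Finally, the binary form $\Phi(t_1a_1+t_2a_2)$ is non-zero and has degree $n>0$, so it has a zero in $\mathbb P^1(\bar k)$. By Lemma \ref{zeros} and (\ref{m}), this zero satisfies $0<\ord(t_2/t_1)<\infty$. If $\Phi$ were a multiple of a form over $\f_5$, the zero would lie in $\mathbb P^1(\overline\f_5)$, where no point has this property. Proposition \ref{crit} now shows that $X$ has $\Lambda(H)$--rank $2^{\aleph_0}$. By Lemma \ref{complex}(2), so does $\CC_5(E/F_\infty)$. This proves (iii), and the theorem.\hfill$\Box$

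\begin{Remarks}
\begin{enumerate}
\item By (i), (ii) and \cite[Proposition 3.4]{CH}, our curves satisfy all the hypotheses of \cite[Theorem 2.8]{Ho}. Their homological $\Lambda(H)$--rank is therefore finite. So of the two candidates for a $\lambda$-invariant compared in \cite[\S2.2]{Ho}, only the homological one is finite in general.

\item The other question left open in \cite{Ho}, in \S2.1 there, is whether the homological rank of a finitely generated module is non-negative for compact open subgroups, without $p$--torsion, of connected reductive groups. It too has a negative answer, obtained by inducing an example of the kind given there by Venjakob. For $p\geqslant5$, let $B\subset{\rm GL}_2(\z_p)$ consist of the matrices $\left(\begin{smallmatrix}\zeta&b\\0&1\end{smallmatrix}\right)$ with $\zeta^{p-1}=1$, and let it act on $N=\z_p$ by $\zeta^{-1}$. The only non-zero homology group is $H_1(B,N)=\z_p$. By Shapiro's lemma, the module induced to ${\rm GL}_2(\z_p)$ has homological rank $-1$.
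\end{enumerate}
\end{Remarks}

We used $p=5$ in an essential way only in Proposition \ref{curves}, where $X(p)$ must have genus zero and rational cusps. Thus we do not settle the following.

\begin{question}
Can the rank (\ref{rank}) be infinite for $p\geqslant7$, or for a curve defined over $\q$?
\end{question}

\end{document}
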